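\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Tail}{Tail}
\DeclareMathOperator*{\essosc}{ess\,osc}

\begin{document}

\title[Degenerate and singular time-fractional equations]{H\"older continuity for degenerate and singular time-fractional equations with anisotropic non-local operators}
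\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35R11, 35B65, Secondary: 35K65, 35K67, 47G20}
\keywords{Caputo fractional derivative, $p$-Laplacian, Porous medium equation, Anisotropic non-local operator, Intrinsic scaling, H\"older continuity}

\begin{abstract}
We prove that bounded weak solutions of the time-fractional $p$-Laplace, porous medium, fast diffusion and doubly nonlinear equations with measurable coefficients are locally H\"older continuous. Every order $\alpha\in(0,1)$ and every exponent is allowed, and solutions may change sign. The same holds when the diffusion is a sum of subdimensional fractional $p_i$-Laplacians whose orders and growth exponents are unrelated. Choi, Kang, Park and Seo estimated the fundamental solution of a linear space-time anisotropic equation through its marginals, one block of variables at a time. Our argument is similar in treating the level sets of a solution block by block, with time as one of the blocks.
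\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivations and goals}
The equations
\begin{equation}\label{eq:models}
\partial_t^\alpha u=\dv\left(|\nabla u|^{p-2}\nabla u\right),\qquad
\partial_t^\alpha U=\Delta\left(|U|^{m-1}U\right)
\end{equation}
are the basic models of nonlinear diffusion with memory. Here $\partial_t^\alpha$ is the Caputo derivative of order $\alpha\in(0,1)$, $p>1$ and $m>0$. For $\alpha=1$, bounded weak solutions are H\"older continuous even if measurable coefficients are inserted \cite{DB93,DGV12}. For $\alpha<1$, Zacher \cite{Z13} proved this in the non-degenerate case. Existence, boundedness and decay are well understood for $p\neq2$ and $m\neq1$ too, but to our knowledge the corresponding continuity theorem has remained open.

We solve this problem for the more general equation
\begin{equation}\label{eq:main}
\partial_t^\alpha b(u)-\dv_y A(z,u,\nabla_yu)+\sum_{i=1}^{\ell}\mathcal L_iu=f,\qquad z=(t,x_1,\dots,x_\ell,y).
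\end{equation}
The function $b$ is increasing, for instance $b(u)=|u|^{q-1}u$ with $q>0$. The field $A$ has $p$-growth. The operator $\mathcal L_i$ is a fractional $p_i$-Laplacian of order $s_i$ with a measurable kernel, and it acts only on the block $x_i\in\R^{d_i}$. Either the local block $y$ or the non-local blocks may be absent. We have two goals:
\begin{itemize}
\item Prove H\"older continuity for the equations \eqref{eq:models}, and for their doubly nonlinear combination, with measurable coefficients and in the full range of exponents.
\item Prove H\"older continuity for $\sum_i\mathcal L_i$, with or without memory, when the pairs $(s_i,p_i)$ are arbitrary.
\end{itemize}

\subsection{Historical Results}
We recall the results closest to ours. The survey \cite{Z19} gives more background on time-fractional diffusion.

\emph{Non-degenerate equations with memory.}
R. Zacher \cite{Z13} obtained the De Giorgi--Nash theorem for the Caputo derivative. A. Kubica, K. Ryszewska and R. Zacher \cite{KRZ24} extended it to derivatives of distributed order. M. Allen, L. Caffarelli and A. Vasseur \cite{ACV16} treated equations that are also non-local in space.

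\emph{Degenerate and singular equations with memory.}
V. Vergara and R. Zacher proved a priori bounds \cite{VZ10} and optimal decay rates \cite{VZ15}. G. Akagi \cite{A19} established well-posedness of fractional gradient flows. P. Wittbold, P. Wolejko and R. Zacher \cite{WWZ21} constructed bounded weak solutions of porous medium type equations with measurable coefficients. H\"older continuity was obtained for two porous medium models whose diffusion is non-local and isotropic \cite{ACV17,DNA19}. Neither model contains \eqref{eq:models}. For $\alpha=1$, sign-changing solutions of the doubly nonlinear equation have been studied in separate ranges of $(p,q)$ \cite{BDL21,BDLS23,LS22}.

\emph{Anisotropic operators.}
J. Chaker and M. Kassmann \cite{CK20} proved H\"older estimates for sums of one-dimensional non-local operators with different orders and $p_i=2$. J. Chaker and M. Kim \cite{CK22} allowed a common exponent $p_1=\dots=p_\ell$. The recent work of L. Schleef \cite{S26} admits general measures and Orlicz growth, with the same growth in every direction. Different exponents $p_i$ appear in the existence theory of \cite{CKW23}, but we know of no continuity theorem for them. For local equations with different exponents, continuity was proved for special configurations in \cite{LS09,LSV20}. The parabolic theory of the fractional $p$-Laplacian \cite{L24,KWZ26,P26} concerns one block and $\alpha=1$.

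\subsection{Description of Approaches}
Two difficulties arise. First, an equation with memory cannot be restarted at an intermediate time. This removes the usual devices of \cite{DB93,DGV12} for carrying information forward in time. Second, the terms of \eqref{eq:main} have different homogeneities. A box on which they are balanced at one level of $u$ is unbalanced at every other level, whereas De Giorgi's method passes through many levels.

A block-by-block argument also appears in the work of J.-H. Choi, J. Kang, D. Park and J. Seo \cite{CKPS25} on maximal regularity for the linear equation $\partial_t^\alpha u=\sum_i\phi_i(\Delta_{x_i})u+f$. Its fundamental solution is the law of an array of independent processes read at a common random time, so it is not a product. Their idea is to integrate out all blocks but one, and to use the resulting marginal estimates on boxes whose sides are tied to a single parameter.

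Equation \eqref{eq:main} has no fundamental solution, and we work with marginals of level sets. Let $v\ge0$ be a normalized solution. Testing with $(k-v)_+$ controls the integrals
$$
\int_{\{v<k\}}\int_{\R^{d_i}}\frac{\left(v(\dots,\xi,\dots)-2k\right)_+^{p_i-1}}{|x_i-\xi|^{d_i+s_ip_i}}\dd\xi\dd z,
$$
and a similar integral over the past. The inner integral is large whenever a marginal of a very high level set of $v$ is bounded below. It follows that $v\ge k$ on almost the whole \emph{cylinder} over that marginal. Each such step removes the dependence of the positivity set on one block. A step may cost an enormous drop in level, but there are only finitely many steps. We can therefore fix the box by the \emph{last} level and choose the other levels backwards.

The proof has three parts:
\begin{itemize}
\item An energy estimate that retains one such integral for each non-local block: Section \ref{sec:energy}.
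\item Expansion of positivity through the marginals, in the order $t,x_1,\dots,x_\ell,y,t$: Section \ref{sec:expansion}.
\item Reduction of the oscillation on nested boxes: Section \ref{sec:proof}.
\end{itemize}
Time occurs twice in the second part. The step in $y$ needs a time interval longer than the balanced one, and the memory then takes us back to a balanced interval. This is why the degenerate and singular cases need no separate treatment.

Several tools come from elsewhere. The extra positive term in non-local energy estimates goes back to L. Caffarelli, C.H. Chan and A. Vasseur \cite{CCV11}. It was used by M. Cozzi \cite{C17} and N. Liao \cite{L24} for the fractional $p$-Laplacian, and in the time variable in \cite{ACV16}. The regularization in Proposition \ref{prop:reg} is the Yosida approximation of \cite{Z08}, written in terms of the stable subordinator. The averaging argument in Lemma \ref{lem:DG} follows an idea of T. Coulhon and L. Saloff-Coste \cite{CSC93}. The step in $y$ is De Giorgi's shrinking lemma, and intrinsic scaling is due to E. DiBenedetto \cite{DB93}.

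\subsection{Notations}
Let $\ell,n\ge0$, $d_1,\dots,d_\ell\ge1$ and $d:=d_1+\dots+d_\ell+n\ge1$. We write
$$
z=(t,X)\in\R^{1+d},\qquad X=(x_1,\dots,x_\ell,y)\in\R^{d_1}\times\dots\times\R^{d_\ell}\times\R^n.
$$
Time is the block with index $0$, so $x_0:=t$ and $d_0:=1$. For $0\le i\le\ell$, the point $z^{i,\xi}$ is obtained from $z$ by replacing $x_i$ with $\xi$. A \emph{box} in $\R^d$ is a product of open balls, one in each block. The space $\R^0$ is a point of measure one, and terms involving $y$ are omitted if $n=0$. We set $[a]^r:=|a|^{r-1}a$ and $a_\pm:=\max\{\pm a,0\}$. Inequalities between functions hold almost everywhere. The \emph{data} are $\alpha,d,\ell,p,p_i,s_i$ and the constant $\Lambda$ below. The letters $c,C$ denote positive constants that depend only on the data, unless stated otherwise.

\section{Main Results}

\subsection{Definition of Non-Local Operators}
Fix $\alpha\in(0,1)$, $s_i\in(0,1)$ and $p,p_i\in(1,\infty)$. Put $\sigma_0:=\alpha$, $\sigma_i:=s_ip_i$ and
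$$
\kappa_0(s):=s^{-1-\alpha}\mathbf 1_{s>0},\qquad \kappa_i(\xi):=|\xi|^{-d_i-\sigma_i}\quad(1\le i\le\ell).
$$

$\bullet$ \textbf{The operator in time.} For an initial datum $u_0$,
$$
\partial_t^\alpha b(u):=\partial_tI_t^{1-\alpha}\left(b(u)-b(u_0)\right),\qquad I_t^{1-\alpha}g:=\frac1{\Gamma(1-\alpha)}\int_0^t(t-s)^{-\alpha}g(s)\dd s.
$$
We always extend $u$ by $u_0$ to all times before the initial one.

$\bullet$ \textbf{The operators in space.} For $1\le i\le \ell$,
$$
\mathcal L_iu(z):=\mathrm{p.v.}\int_{\R^{d_i}}\left[u(z)-u(z^{i,\xi})\right]^{p_i-1}a_i(z,\xi)\,\kappa_i(x_i-\xi)\dd\xi.
$$

\begin{assumption}\label{ass}
There is $\Lambda\ge1$ such that the following hold.
\begin{enumerate}[(i)]
\item Each $a_i$ is measurable, $a_i(z,\xi)=a_i(z^{i,\xi},x_i)$, and $\Lambda^{-1}\le a_i\le\Lambda$.
\item $A$ is a Carath\'eodory function with $A(z,u,\eta)\cdot\eta\ge\Lambda^{-1}|\eta|^p$ and $|A(z,u,\eta)|\le\Lambda|\eta|^{p-1}$.
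\item $b:\R\to\R$ is continuous and strictly increasing, and for all non-trivial compact intervals $I'\subset I$,
\begin{equation}\label{eq:b}
\Lambda^{-1}\left(\frac{|I'|}{|I|}\right)^{\Lambda}\le\frac{|b(I')|}{|b(I)|}\le\Lambda\left(\frac{|I'|}{|I|}\right)^{1/\Lambda}.
\end{equation}
\item If $n\ge1$ and $\ell\ge1$, then $p\ge\max_ip_i$.
\end{enumerate}
\end{assumption}

If $n=0$, we define $p:=\max_ip_i$. Thus $p\ge p_i$ in all cases.

\begin{remark}\label{rmk:power}
The function $b(r)=[r]^q$ satisfies \eqref{eq:b} for every $q>0$, with $\Lambda$ depending on $q$. Indeed, with $M_I:=\max_{r\in I}|r|$, the length $|b(I)|$ is comparable to $|I|M_I^{q-1}$, and $1\le M_I/M_{I'}\le3|I|/|I'|$.
\end{remark}

\subsection{Solution spaces}
Let $\Omega\subset\R^d$ be open and $0<T<\infty$. With all integrals in $z$ taken over $0<t<T$, set
\begin{align*}
\cE_*(u,\varphi)&:=\int A(z,u,\nabla_yu)\cdot\nabla_y\varphi\dd z,\\
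\cE_i(u,\varphi)&:=\frac12\iint\left[u(z)-u(z^{i,\xi})\right]^{p_i-1}\left(\varphi(z)-\varphi(z^{i,\xi})\right)a_i(z,\xi)\kappa_i(x_i-\xi)\dd\xi\dd z,
\end{align*}
and $\cE:=\cE_*+\sum_{i=1}^\ell\cE_i$. For a set $G\subset\R^{1+d}$, define
$$
[u]_{i,G}^{p_i}:=\iint_{\{z\in G,\ z^{i,\xi}\in G\}}\left|u(z)-u(z^{i,\xi})\right|^{p_i}\kappa_i(x_i-\xi)\dd\xi\dd z.
$$

\begin{definition}\label{def:sol}
Let $u_0\in L_\infty(\R^d)$ and $f\in L_\infty((0,T)\times\Omega)$. A function $u\in L_\infty((0,T)\times\R^d)$ is a \emph{bounded weak solution} of \eqref{eq:main} in $(0,T)\times\Omega$ if the following hold for every box $O\Subset\Omega$.
\begin{enumerate}[(i)]
\item For $T'<T$ and $G=(0,T')\times O$, we have $\nabla_yu\in L_p(G)$ and $[u]_{i,G}<\infty$ for $1\le i\le\ell$.
\item For every $\varphi\in C_c^\infty([0,T)\times O)$,
$$
-\int I_t^{1-\alpha}\left(b(u)-b(u_0)\right)\partial_t\varphi\dd z+\cE(u,\varphi)=\int f\varphi\dd z.
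$$
\end{enumerate}
\end{definition}

If $\ell=0$, the values of $u$ outside $\Omega$ play no role. No regularity in time is assumed, so the use of truncations of $u$ as test functions needs justification. Let $\cX$ be the space of functions on $\R^{1+d}$ with finite norm
$$
\|\psi\|_{\cX}:=\|\psi\|_{L_1}+\|\nabla_y\psi\|_{L_p}+\sum_{i=1}^\ell[\psi]_{i,\R^{1+d}}.
$$

\begin{proposition}\label{prop:reg}
There are non-negative functions $\kappa^\lambda\in L_1((0,\infty))$, $\lambda>0$, with
\begin{equation}\label{eq:kappa}
\kappa^\lambda\le C(\alpha)\kappa_0,\qquad\lim_{\lambda\to\infty}\kappa^\lambda(s)=\frac{\alpha}{\Gamma(1-\alpha)}\kappa_0(s)\quad(s>0),
\end{equation}
and with the following property. If $u$ is a bounded weak solution, $O\Subset\Omega$ is a box, and $\psi\in\cX$ has compact support in $(0,T)\times O$, then
\begin{equation}\label{eq:reg}
\lim_{\lambda\to\infty}\int\psi(z)\int_{-\infty}^t\left(b(u(s,X))-b(u(z))\right)\kappa^\lambda(t-s)\dd s\dd z-\cE(u,\psi)=-\int f\psi\dd z.
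\end{equation}
\end{proposition}

The proof is deferred to Section \ref{sec:reg}.

\subsection{Statement of Main result}
Fix $\bar z=(\bar t,\bar X)$. For a non-trivial compact interval $I$ and $F>0$, define $R_0,\dots,R_\ell,R_*$ by
\begin{equation}\label{eq:sides}
\frac{|b(I)|}{R_0^\alpha}=\frac{|I|^{p_i-1}}{R_i^{\sigma_i}}=\frac{|I|^{p-1}}{R_*^p}=F\qquad(1\le i\le\ell),
\end{equation}
and set
$$
P(I,F):=(\bar t-R_0,\bar t)\times\prod_{i=1}^\ell B_{R_i}(\bar x_i)\times B_{R_*}(\bar y).
$$

\begin{theorem}\label{thm:main}
Under Assumption \ref{ass}, there is $\gamma\in(0,1)$, depending only on the data, such that every bounded weak solution $u$ of \eqref{eq:main} has a representative in $C^\gamma_{loc}((0,T)\times\Omega)$.

More precisely, let $I_0$ be a non-trivial compact interval containing the values of $u$ and $u_0$. Let $F_0>0$ satisfy $F_0\ge\|f\|_{L_\infty}$ and $P(I_0,F_0)\Subset(0,T)\times\Omega$, and let $R$ be the smallest of the corresponding numbers in \eqref{eq:sides}. Then
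\begin{equation}\label{eq:osc}
\essosc_{(\bar t-r,\bar t)\times B_r(\bar X)}u\le2|I_0|\left(\frac rR\right)^\gamma,\qquad0<r\le R.
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:main}
(i) Let $\alpha\in(0,1)$, $p>1$, $q>0$, and let $A$ satisfy Assumption \ref{ass}~(ii). If $f$ is bounded, every bounded weak solution of
$$
\partial_t^\alpha\left(|u|^{q-1}u\right)=\dv A(t,y,u,\nabla u)+f
$$
is locally H\"older continuous. In particular, this holds for both equations in \eqref{eq:models}, for all $p>1$ and $m>0$.

(ii) Let $s_i\in(0,1)$ and $p_i\in(1,\infty)$ be arbitrary, and let the $a_i$ be independent of $t$ and satisfy Assumption \ref{ass}~(i). If $f$ is bounded, every bounded weak solution of the stationary equation $\sum_i\mathcal L_iu=f$ in $\Omega$ is locally H\"older continuous. If $\Omega=\R^d$ and $f=0$, then $u$ is constant.
\end{corollary}

\begin{remark}
Assumption \ref{ass}~(iv) is void in both parts of Corollary \ref{cor:main}. We do not know whether it can be dropped when local and non-local blocks occur together. Our exponent degenerates as $\alpha\uparrow1$ or $s_i\uparrow1$, so nothing is claimed for purely local anisotropic equations.
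\end{remark}

\begin{remark}\label{rmk:scaling}
The class of equations is invariant under $u\mapsto-u$, with $b(r)$ replaced by $-b(-r)$. It is also invariant under the following scaling. Given $\mu\in\R$ and $k,F>0$, let $r_0,\dots,r_\ell,r_*$ be the numbers \eqref{eq:sides} for $I=[\mu,\mu+k]$, and put
\begin{equation}\label{eq:scaling}
v(z):=\frac{u(\bar t+r_0t,\bar x_1+r_1x_1,\dots,\bar y+r_*y)-\mu}{k},\qquad\beta(a):=\frac{b(\mu+ka)-b(\mu)}{b(\mu+k)-b(\mu)}.
\end{equation}
Then $v$ solves an equation of the form \eqref{eq:main} in the transformed cylinder, with the same data. The function $b$ becomes $\beta$, and the right-hand side is divided by $F$. Moreover $\beta(0)=0$, $\beta(1)=1$, and \eqref{eq:b} gives
\begin{equation}\label{eq:beta}
\Lambda^{-1}(a'/a)^{1/\Lambda}\le\beta(a')/\beta(a)\le\Lambda(a'/a)^\Lambda,\qquad0<a\le a'.
\end{equation}
\end{remark}

\section{Energy Estimates for Space-Time Anisotropic Non-Local Operators}\label{sec:energy}

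In this section and the next, $v$ is a bounded weak solution of \eqref{eq:main} with $\beta$ in place of $b$, where $\beta(0)=0$ and $\beta(1)=1$. The initial time is negative, as in Remark \ref{rmk:scaling}. Let $D$ be the product of the unit balls of the spatial blocks, and put
$$
Q_\tau:=(-\tau,0)\times D,\qquad\theta Q_\tau:=(-\theta\tau,0)\times\theta D.
$$
We define
\begin{align*}
\cS_0^k(z)&:=\int_{\R}\left(\beta(v(s,X))-\beta(k)\right)_+\kappa_0(t-s)\dd s,\\
\cS_i^k(z)&:=\int_{\R^{d_i}}\left(v(z^{i,\xi})-k\right)_+^{p_i-1}\kappa_i(x_i-\xi)\dd\xi\qquad(1\le i\le\ell),\\
\Tail(z)&:=\int_\R\beta(v(s,X))_-\,\kappa_0(t-s)\dd s+\sum_{i=1}^\ell\int_{\R^{d_i}}v(z^{i,\xi})_-^{p_i-1}\kappa_i(x_i-\xi)\dd\xi.
\end{align*}

\begin{definition}
For $\tau\ge1$, we say that $\mathbf H(\tau)$ holds if the closure of $2Q_\tau$ lies in the open cylinder where $v$ solves the equation, and
$$
v\ge0\quad\text{and}\quad|f|+\Tail\le1\qquad\text{in }2Q_\tau.
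$$
\end{definition}

Clearly $\mathbf H(\tau)$ implies $\mathbf H(\tau')$ for $1\le\tau'\le\tau$. The main result of this section is the following.

\begin{theorem}\label{thm:energy}
Assume $\mathbf H(\tau)$. Let $k\ge1/2$, $1/2\le\theta'<\theta\le2$ and $w:=(k-v)_+$. Then
\begin{equation}\label{eq:energy}
\int_{\theta'Q_\tau}\Big(|\nabla_yw|^p+w\sum_{i=0}^\ell\cS_i^k\Big)\dd z\le\frac{Ck}{(\theta-\theta')^p}\Big(k^{p-1}+\frac{\beta(k)}{\tau^\alpha}\Big)\left|\{v<k\}\cap\theta Q_\tau\right|.
\end{equation}
\end{theorem}

\begin{proof}
Put $\vartheta:=\theta-\theta'$, $t_1:=-\theta\tau$ and $G:=\{v<k\}\cap\theta Q_\tau$. Take a Lipschitz function $0\le\zeta\le1$ that equals $1$ on $\theta'Q_\tau$ and vanishes on $\{t<0\}\setminus\frac{\theta+\theta'}2Q_\tau$, with
$$
|\nabla_X\zeta|\le C/\vartheta,\qquad|\partial_t\zeta|\le C/(\vartheta\tau).
$$
Set $\chi:=\zeta^p$ and $\psi:=w\chi\mathbf 1_{t<0}$. By Definition \ref{def:sol}~(i), $\psi\in\cX$, so \eqref{eq:reg} applies. Since $0\le w\le k$ in $2Q_\tau$, its right-hand side is at most $k|G|$. We bound each term on its left-hand side from below.

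\textbf{Step 1.} The local block. Assumption \ref{ass}~(ii) and Young's inequality give
\begin{equation}\label{eq:e1}
-\cE_*(v,\psi)\ge c\int_{\theta Q_\tau}|\nabla_yw|^p\chi\dd z-C\vartheta^{-p}k^p|G|.
\end{equation}

\textbf{Step 2.} The non-local blocks. Fix $1\le i\le\ell$, write $z':=z^{i,\xi}$, and consider
$$
\Theta:=\left[v(z')-v(z)\right]^{p_i-1}\left(\psi(z)-\psi(z')\right).
$$
This expression is symmetric in $z$ and $z'$.

First let $z,z'\in\theta Q_\tau$. By symmetry we may take $v(z)<v(z')$, and $\Theta=0$ unless $v(z)<k$. If $v(z')\ge k$, then $\Theta\ge\psi(z)(v(z')-k)_+^{p_i-1}$. If $v(z')<k$, put $e:=v(z')-v(z)=w(z)-w(z')$. Then
\begin{align*}
\Theta&=e^{p_i}\chi(z')-e^{p_i-1}w(z)\left(\chi(z')-\chi(z)\right)\\
&\ge e^{p_i}\zeta(z')^p-pk\,e^{p_i-1}\zeta(z')^{p-1}|\zeta(z')-\zeta(z)|\ \ge\ -Ck^{p_i}|\zeta(z')-\zeta(z)|^{p_i}.
\end{align*}
The last step is Young's inequality, together with $(p-1)p_i/(p_i-1)\ge p$. Note also that $\int\min\{1,|\xi|/\vartheta\}^{p_i}\kappa_i(\xi)\dd\xi\le C\vartheta^{-\sigma_i}$.

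Next let $z\in\theta Q_\tau$ and $z'\notin\theta Q_\tau$. Then $\psi(z')=0$, and $\Theta=0$ unless $\psi(z)>0$. In that case $0\le v(z)<k$ and $|x_i-\xi|\ge\vartheta/2$, and
$$
\Theta\ge\psi(z)\left((v(z')-k)_+^{p_i-1}-\left(k+v(z')_-\right)^{p_i-1}\right).
$$
We integrate these bounds and use $\Tail\le1$, $k\ge1/2$ and $\sigma_i<p_i\le p$. The result is
\begin{equation}\label{eq:e2}
-\cE_i(v,\psi)\ge c\int\psi\,\cS_i^k\dd z-C\vartheta^{-p}k^p|G|.
\end{equation}

\textbf{Step 3.} The memory. Define $\Phi(a):=\int_a^\infty(k-r)_+\dd\beta(r)$, so that $0\le\Phi(a)\le k\beta(k)\mathbf 1_{a<k}$ for $a\ge0$. For all $a,a'\in\R$,
\begin{equation}\label{eq:convex}
(k-a)_+\left(\beta(a')-\beta(a)\right)\ge\Phi(a)-\Phi(a')+(k-a)_+\left(\beta(a')-\beta(k)\right)_+.
\end{equation}
Indeed, if $a<k$ and $a\le a'$, then
$$
\Phi(a)-\Phi(a')\le(k-a)\left(\beta(\min\{a',k\})-\beta(a)\right).
$$
If $k\le a\le a'$, both sides of \eqref{eq:convex} vanish. If $a'<a$, its last term vanishes and $\Phi(a')-\Phi(a)\ge(k-a)_+(\beta(a)-\beta(a'))$.

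Fix $X\in\theta D$ and suppress it from the notation. For $t_1<s<t<0$, we apply \eqref{eq:convex} with $a=v(t)$ and $a'=v(s)$. By Fubini's theorem, the terms containing $\Phi$ contribute
\begin{multline*}
\int_{t_1}^0\int_{t_1}^t\chi(t)\left(\Phi(v(t))-\Phi(v(s))\right)\kappa^\lambda(t-s)\dd s\dd t\\
=\int_{t_1}^0\Phi(v(s))\int_0^{2\tau}\left(\chi(s)\mathbf 1_{r<s-t_1}-\chi(s+r)\mathbf 1_{r<-s}\right)\kappa^\lambda(r)\dd r\dd s.
\end{multline*}
The last bracket is at least $-Cr/(\vartheta\tau)$. For $r<s-t_1$ this follows from the Lipschitz bound on $\chi$. For $r\ge s-t_1$ we also use $\chi(t_1)=0$ and $s+r-t_1\le2r$. By \eqref{eq:kappa}, the contribution is at least $-C\vartheta^{-1}\tau^{-\alpha}\int_{t_1}^0\Phi(v(s))\dd s$.

For $s\le t_1$ and $\psi(t)>0$, we have $t-s\ge\vartheta\tau/2$ and
$$
\beta(v(s))-\beta(v(t))\ge\left(\beta(v(s))-\beta(k)\right)_+-\beta(k)-\beta(v(s))_-.
$$
We add the two ranges of $s$ and integrate in $X$. By \eqref{eq:kappa}, Fatou's lemma and $\Tail\le1$, the limit in \eqref{eq:reg} is at least
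\begin{equation}\label{eq:e3}
c\int\psi\,\cS_0^k\dd z-Ck\left(\vartheta^{-1}\tau^{-\alpha}\beta(k)+1\right)|G|.
\end{equation}
Inserting \eqref{eq:e1}, \eqref{eq:e2} and \eqref{eq:e3} into \eqref{eq:reg} proves the theorem.
\end{proof}

\begin{corollary}\label{cor:marginal}
Assume $\mathbf H(\tau)$ and put $\nu:=\max\{p-1,\Lambda\}$. For $k\ge1$, $M>0$ and $0\le i\le\ell$,
$$
\left|\{z\in Q_\tau:\ v(z)<k,\ \cS_i^{2k}(z)\ge M\}\right|\le\frac{Ck^\nu}{M}|Q_\tau|.
$$
\end{corollary}

\begin{proof}
Apply \eqref{eq:energy} at the level $2k$ with $\theta'=1$ and $\theta=2$. On $\{v<k\}$ we have $w>k$, and $\beta(2k)\le\Lambda(2k)^\Lambda$ by \eqref{eq:beta}.
\end{proof}

\section{Expansion of Positivity through Marginals}\label{sec:expansion}

The next theorem turns information in measure, located in the distant past, into a pointwise bound at the present time.

\begin{theorem}\label{thm:expansion}
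There are $\tau_*,M_*\ge1$, depending only on the data, with the following property. Assume $\mathbf H(\tau_*)$. Suppose that $S\ge\tau_*$ and $L$ satisfy $\beta(L)\ge M_*S^\alpha$ and
\begin{equation}\label{eq:half}
\left|\{v\ge L\}\cap\left((-2S,-S)\times D\right)\right|\ge\tfrac12S|D|.
\end{equation}
Then $v\ge1/2$ in $\frac12Q_1$.
\end{theorem}

We prove it at the end of the section, after the following De Giorgi lemma.

\begin{lemma}\label{lem:DG}
There is $\varepsilon_0>0$, depending only on the data, such that if $\mathbf H(1)$ holds and $|\{v<1\}\cap Q_1|\le\varepsilon_0|Q_1|$, then $v\ge1/2$ in $\frac12Q_1$.
\end{lemma}

\begin{proof}
For $j\ge0$, set
$$
k_j:=\tfrac12+2^{-j-1},\qquad\delta_j:=k_j-k_{j+1},\qquad Y_j:=|\{v<k_j\}\cap k_jQ_1|,
$$
and let $\sigma:=\min\{\sigma_0,\dots,\sigma_\ell\}<1$. We claim that
\begin{equation}\label{eq:rec}
Y_{j+1}\le C^{j+1}Y_j^{1+\frac\sigma{d+1}}.
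\end{equation}
This implies $Y_j\to0$ if $Y_0$ is small enough \cite[Chapter I, Lemma 4.1]{DB93}, which proves the lemma.

We may assume $Y_j>0$. Define $\varrho$ by $|D|\varrho^{d+1}=2Y_j$. If $\varrho\ge\delta_j/2$, then $Y_{j+1}\le Y_j\le(2\varrho/\delta_j)^\sigma Y_j$, and \eqref{eq:rec} follows. So let $\varrho<\delta_j/2$, and put $Q':=(k_{j+1}+\delta_j/2)Q_1$.

\textbf{Step 1.} Reduction to one block. Let $H_0,\dots,H_{\ell+1}$ be independent random vectors in $\R^{1+d}$, each lying in one block. The time step $H_0$ is uniform on $(-\varrho,0)$. For $1\le i\le\ell$, $H_i$ is uniform on the ball of radius $\varrho$ in the block $x_i$. The vector $H_{\ell+1}$ is uniform on the ball of radius $\varrho$ in the block $y$, and it is zero if $n=0$.

For $z\in k_{j+1}Q_1$, the points $z_i:=z+H_0+\dots+H_{i-1}$, $0\le i\le\ell+2$, lie in $Q'$. The last one is uniform on a subset of $k_jQ_1$ of measure $2Y_j$. Hence
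$$
\mathbb P\left(v(z_{\ell+2})\ge k_j\right)\ge\tfrac12.
$$
Put $\epsilon:=\delta_j/(\ell+2)$ and $l_i:=k_{j+1}+i\epsilon$, so that $l_{\ell+2}=k_j$. If $v(z_0)<l_0$ and $v(z_{\ell+2})\ge l_{\ell+2}$, there is an $i$ with $v(z_i)<l_i$ and $v(z_{i+1})\ge l_{i+1}$. We integrate in $z$ and use the translation invariance of Lebesgue measure. This gives $Y_{j+1}\le2\sum_{i=0}^{\ell+1}Z_i$, where
$$
Z_i:=\mathbb E\left|\{z\in Q':\ z+H_i\in Q',\ v(z)<l_i,\ v(z+H_i)\ge l_{i+1}\}\right|.
$$

\textbf{Step 2.} Estimate of $Z_i$. For $1/2\le k\le k_j$, Theorem \ref{thm:energy} bounds the integral in \eqref{eq:energy}, taken over $Q'$, by $C^{j+1}Y_j$.

Let $0\le i\le\ell$ and take $k=l_i+\epsilon/2$. Then $w\ge\epsilon/2$ on $\{v<l_i\}$. The density of $-H_i$ in its block is at most $C\varrho^{\sigma_i}\kappa_i$. Moreover, $\beta(l_{i+1})-\beta(k)\ge\Lambda^{-1}(\epsilon/2)^\Lambda$ by \eqref{eq:b} with $I=[0,1]$. Therefore
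$$
\mathbb P\left(v(z+H_i)\ge l_{i+1}\right)\le C\epsilon^{-\nu}\varrho^{\sigma_i}\cS_i^k(z),
$$
and so $Z_i\le C^{j+1}\varrho^{\sigma_i}Y_j$.

If $n=0$, then $Z_{\ell+1}=0$. Otherwise take $k=k_j$. On the set defining $Z_{\ell+1}$ we have $w(z)-w(z+H_{\ell+1})\ge\epsilon$. Since $Q'$ is convex, H\"older's inequality gives
$$
Z_{\ell+1}\le\frac\varrho\epsilon\int_{Q'}|\nabla_yw|\dd z\le\frac\varrho\epsilon\,Y_j^{1-1/p}\left(C^{j+1}Y_j\right)^{1/p}.
$$
Thus $Y_{j+1}\le C^{j+1}\varrho^\sigma Y_j$, which is \eqref{eq:rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:expansion}]
Let $\varepsilon\in(0,1)$, to be fixed at the end. The constants $c,C$ below do not depend on $\varepsilon$ or on the parameters chosen in Step 0.

\textbf{Step 0.} Choice of the levels, from the lowest to the highest. Take an integer $J\ge1$ with $J^{-(p-1)/p}\le\varepsilon$. For $K\ge2$, define $\tau\ge2$ by
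\begin{equation}\label{eq:tau}
\tau^\alpha:=\max\left\{2^\alpha,\ \beta(2^JK)K^{1-p}\right\}.
\end{equation}
By \eqref{eq:beta},
$$
\beta(K)\tau^{-\alpha}\ge\min\left\{(2\Lambda)^{-1}K^{1/\Lambda},\ \Lambda^{-1}2^{-J\Lambda}K^{p-1}\right\}.
$$
Hence we can fix $K$, depending only on $\varepsilon$ and the data, such that
\begin{equation}\label{eq:K}
\beta(K)\ge2\beta(2),\qquad\beta(K)\tau^{-\alpha}\ge1/\varepsilon.
\end{equation}
The number $\tau$ depends on $\beta$, but $\tau\le\tau_*$ if we set $\tau_*^\alpha:=\Lambda(2^JK)^\Lambda$. In particular, $\mathbf H(\tau)$ holds. Finally, define
\begin{gather*}
K_\ell:=2^JK,\qquad K_{i-1}:=\max\left\{4K_i,\ (K_i^\nu/\varepsilon)^{1/(p_i-1)}\right\}\quad(i=\ell,\dots,1),\\
M_*:=\max\left\{2\Lambda(2K_0)^\Lambda,\ K_0^\nu/\varepsilon\right\}.
\end{gather*}

For $0\le i\le\ell$, write $D=D_i'\times D_i''$, where $D_i'$ is the product of the unit balls in $x_1,\dots,x_i$. In Steps 1 and 2 we construct sets $E_i\subset D_i''$ such that $\cC_i:=(-\tau,0)\times D_i'\times E_i$ satisfies
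\begin{equation}\label{eq:claim}
|E_i|\ge2^{-i-2}|D_i''|,\qquad|\{v<K_i\}\cap\cC_i|\le C\varepsilon|Q_\tau|.
\end{equation}

\textbf{Step 1.} Integrating out $t$. Put
$$
E_0:=\left\{X\in D:\ |\{s\in(-2S,-S):v(s,X)\ge L\}|\ge S/4\right\}.
$$
By \eqref{eq:half}, $|E_0|\ge|D|/4$. We have $\beta(L)\ge M_*\ge2\beta(2K_0)$ and $S\ge\tau$. Hence, for $z\in\cC_0$,
$$
\cS_0^{2K_0}(z)\ge\frac{\beta(L)}2\cdot\frac S4\cdot(2S)^{-1-\alpha}\ge\frac{M_*}{32}\ge\frac{K_0^\nu}{32\varepsilon}.
$$
Corollary \ref{cor:marginal} now gives \eqref{eq:claim} for $i=0$.

\textbf{Step 2.} Integrating out $x_i$. Let $1\le i\le\ell$, and assume \eqref{eq:claim} for $i-1$. Let $B$ be the unit ball of $\R^{d_i}$, and put
$$
E_i:=\left\{X''\in D_i'':\ |\{\xi\in B:(\xi,X'')\in E_{i-1}\}|\ge2^{-i-2}|B|\right\}.
$$
Fubini's theorem gives $|E_i|\ge2^{-i-2}|D_i''|$. Let $\mathcal N$ be the set of $z\in Q_\tau$ such that
$$
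\left|\{\xi\in B:\ z^{i,\xi}\in\cC_{i-1},\ v(z^{i,\xi})<K_{i-1}\}\right|>2^{-i-3}|B|.
$$
By Chebyshev's inequality and the induction hypothesis, $|\mathcal N|\le C\varepsilon|Q_\tau|$. If $z\in\cC_i\setminus\mathcal N$, then $v(z^{i,\xi})\ge K_{i-1}$ for $\xi$ in a subset of $B$ of measure at least $2^{-i-3}|B|$. Since $K_{i-1}\ge4K_i$, it follows that
$$
\cS_i^{2K_i}(z)\ge cK_{i-1}^{p_i-1}\ge cK_i^\nu/\varepsilon.
$$
Corollary \ref{cor:marginal} gives \eqref{eq:claim} for $i$.

\textbf{Step 3.} Integrating out $y$. We show that
\begin{equation}\label{eq:full}
|\{v<K\}\cap Q_\tau|\le C\varepsilon|Q_\tau|.
\end{equation}
If $n=0$, then $\cC_\ell=Q_\tau$, and \eqref{eq:full} follows from \eqref{eq:claim}. Let $n\ge1$, so that $B:=D_\ell''$ is the unit ball of $\R^n$. Put
$$
\mathcal G:=\left\{(t,x)\in(-\tau,0)\times D_\ell':\ |\{y\in B:v(t,x,y)\ge K_\ell\}|\ge2^{-\ell-3}|B|\right\}.
$$
By \eqref{eq:claim} and Chebyshev's inequality, $|Q_\tau\setminus(\mathcal G\times B)|\le C\varepsilon|Q_\tau|$.

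Let $k_j:=2^{-j}K_\ell$ for $0\le j\le J$, so that $k_J=K$. By \eqref{eq:tau}, $\beta(k_j)\tau^{-\alpha}\le K^{p-1}\le k_j^{p-1}$. Theorem \ref{thm:energy} therefore gives
\begin{equation}\label{eq:grad}
\int_{Q_\tau\cap\{v<k_j\}}|\nabla_yv|^p\dd z\le Ck_j^p|Q_\tau|.
\end{equation}
The sets $G_j:=Q_\tau\cap\{k_{j+1}<v<k_j\}$, $0\le j<J$, are disjoint, so $|G_j|\le|Q_\tau|/J$ for some $j$. We use De Giorgi's inequality \cite[Chapter I, Lemma 2.2]{DB93}: for $g\in W^1_1(B)$ and $a<a'$,
$$
(a'-a)\,|\{g<a\}|\,|\{g\ge a'\}|\le C(n)\int_{\{a<g<a'\}}|\nabla g|\dd y.
$$
Apply it to $g=v(t,x,\cdot)$ with $a=k_{j+1}$ and $a'=k_j$, and integrate over $(t,x)\in\mathcal G$. By H\"older's inequality and \eqref{eq:grad},
$$
|\{v<K\}\cap(\mathcal G\times B)|\le\frac C{k_j}\int_{G_j}|\nabla_yv|\dd z\le CJ^{-(p-1)/p}|Q_\tau|\le C\varepsilon|Q_\tau|.
$$
This proves \eqref{eq:full}.

\textbf{Step 4.} Integrating out $t$ again. Put
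$$
E:=\left\{X\in D:\ |\{s\in(-\tau,-\tau/2):v(s,X)\ge K\}|\ge\tau/4\right\}.
$$
By \eqref{eq:full}, $|D\setminus E|\le C\varepsilon|D|$. For $z\in(-1,0)\times E$, the inequalities $\tau\ge2$ and \eqref{eq:K} give
$$
\cS_0^2(z)\ge\frac{\beta(K)}2\cdot\frac\tau4\cdot\tau^{-1-\alpha}\ge\frac1{8\varepsilon}.
$$
Corollary \ref{cor:marginal}, applied on $Q_1$ with $k=1$, yields
$$
|\{v<1\}\cap Q_1|\le C\varepsilon|Q_1|.
$$
We fix $\varepsilon$ so that $C\varepsilon\le\varepsilon_0$. Lemma \ref{lem:DG} completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

With $\tau_*,M_*$ from Theorem \ref{thm:expansion}, fix $\delta\in(0,1/4]$ such that
\begin{equation}\label{eq:delta}
\Lambda^22^\Lambda M_*\tau_*^\alpha(2\delta)^{1/\Lambda}\le1.
\end{equation}
Let $N\ge4^{2p}$ be a large constant, to be chosen depending only on the data. Put
$$
F_m:=N^mF_0,\qquad\omega_m:=(1-\delta)^m|I_0|.
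$$
We construct compact intervals $I_0\supset I_1\supset\cdots$ with $|I_m|=\omega_m$ such that
\begin{equation}\label{eq:ind}
u\in I_m\quad\text{in }P_m:=P(I_m,F_m).
\end{equation}
Denote the numbers \eqref{eq:sides} of $P_m$ by $R_{i,m}$ and $R_{*,m}$. They decrease in $m$, so the $P_m$ are nested. The case $m=0$ holds by assumption. Suppose that $I_0,\dots,I_m$ have been found.

\textbf{Step 1} (The alternative). Put
$$
k:=2\delta\omega_m,\qquad F:=\sqrt NF_m,\qquad\rho^\alpha:=\frac{|b(I_m)|}{\Lambda2^\Lambda M_*F},
$$
and define $r_1,\dots,r_\ell,r_*$ by $k^{p_i-1}r_i^{-\sigma_i}=k^{p-1}r_*^{-p}=F$. These numbers do not change under $u\mapsto-u$. By that symmetry, we may assume that $u$ is at least the midpoint of $I_m$ on half or more of
$$
(\bar t-2\rho,\bar t-\rho)\times\prod_{i=1}^\ell B_{r_i}(\bar x_i)\times B_{r_*}(\bar y).
$$
Let $\mu:=\min I_m$, and define $r_0$, $v$ and $\beta$ as in Remark \ref{rmk:scaling}. Then \eqref{eq:half} holds with $S:=\rho/r_0$ and $L:=\omega_m/(2k)$. By \eqref{eq:b} and \eqref{eq:delta},
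$$
S^\alpha=\frac{|b(I_m)|}{\Lambda2^\Lambda M_*\left(b(\mu+k)-b(\mu)\right)}\ge\tau_*^\alpha,\qquad
\beta(L)=\frac{b(\mu+\omega_m/2)-b(\mu)}{b(\mu+k)-b(\mu)}\ge M_*S^\alpha.
$$

\textbf{Step 2} (Verification of $\mathbf H(\tau_*)$). We have $\tau_*r_0\le\rho$. Each of the ratios
$$
(\rho/R_{0,m})^\alpha,\qquad(r_i/R_{i,m})^{\sigma_i},\qquad(r_*/R_{*,m})^p
$$
is at most $N^{-1/2}\le4^{-p}$. In the original variables, $2Q_{\tau_*}$ is therefore contained in the cylinder $P'$ obtained by halving all sides of $P_m$, keeping $\bar z$ fixed. In particular, $v\ge0$ in $2Q_{\tau_*}$.

In the original variables, $F\cdot\Tail$ equals
\begin{equation}\label{eq:tail}
\int_\R\left(b(\mu)-b(u(s,X))\right)_+\kappa_0(t-s)\dd s+\sum_{i=1}^\ell\int_{\R^{d_i}}\left(\mu-u(z^{i,\xi})\right)_+^{p_i-1}\kappa_i(x_i-\xi)\dd\xi.
\end{equation}
Let $z\in P'$ and $0\le i\le\ell$, and consider only $\xi<t$ if $i=0$. By \eqref{eq:ind}, the $i$-th integrand vanishes when $|\xi-\bar x_i|<R_{i,m}$. Otherwise $|x_i-\xi|\ge|\xi-\bar x_i|/2$. Let $j\in\{0,\dots,m\}$ be the least index with $|\xi-\bar x_i|\ge R_{i,j}$. Then both $u(z^{i,\xi})$ and $\mu$ belong to $I_{j-1}$, where $I_{-1}:=I_0$. Also $|I_{j-1}|\le2\omega_j$ and $|b(I_{j-1})|\le\Lambda2^\Lambda|b(I_j)|$. Hence \eqref{eq:tail} is at most
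$$
C\sum_{j=0}^m\Big(\frac{|b(I_j)|}{R_{0,j}^\alpha}+\sum_{i=1}^\ell\frac{\omega_j^{p_i-1}}{R_{i,j}^{\sigma_i}}\Big)\le C\sum_{j=0}^mF_j\le CF_m,
$$
with $C$ independent of $m$ and $N$. Since $\|f\|_{L_\infty}\le F_m$, condition $\mathbf H(\tau_*)$ holds once $\sqrt N\ge C+1$.

\textbf{Step 3} (The next interval). By Theorem \ref{thm:expansion},
\begin{equation}\label{eq:gain}
u\ge\mu+\delta\omega_m\quad\text{in }(\bar t-r_0/2,\bar t)\times\prod_{i=1}^\ell B_{r_i/2}(\bar x_i)\times B_{r_*/2}(\bar y).
\end{equation}
Set $I_{m+1}:=[\mu+\delta\omega_m,\mu+\omega_m]$. By \eqref{eq:b} and \eqref{eq:sides}, each of the ratios
$$
(R_{0,m+1}/r_0)^\alpha,\qquad(R_{i,m+1}/r_i)^{\sigma_i},\qquad(R_{*,m+1}/r_*)^p
$$
is at most $\Lambda(2\delta)^{-\nu}N^{-1/2}$. We fix $N$ so large that this number is at most $2^{-p}$. Then $P_{m+1}$ lies in the cylinder in \eqref{eq:gain}, and \eqref{eq:ind} holds for $m+1$.

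\textbf{Step 4} (Conclusion). We have $\omega_{m+1}\ge\omega_m/2$ and $|b(I_{m+1})|\ge\Lambda^{-1}2^{-\Lambda}|b(I_m)|$. So there is $c_1\in(0,1/2)$, depending only on the data, such that each side of $P_{m+1}$ is at least $c_1$ times the corresponding side of $P_m$. Put $\gamma:=\log(1-\delta)/\log c_1\in(0,1)$. If $c_1^{m+1}R<r\le c_1^mR$, then $(\bar t-r,\bar t)\times B_r(\bar X)\subset P_m$ and
$$
\omega_m\le2|I_0|c_1^{\gamma(m+1)}\le2|I_0|(r/R)^\gamma.
$$
This proves \eqref{eq:osc}. For $\bar z$ in a compact subset of $(0,T)\times\Omega$, one value of $F_0$ serves for all $\bar z$. Two nearby Lebesgue points of $u$ at distance $r$ lie in a common open cylinder $(\bar t-3r,\bar t)\times B_{3r}(\bar X)$. Hence \eqref{eq:osc} gives a representative in $C^\gamma_{loc}$. \qed

\begin{proof}[Proof of Corollary \ref{cor:main}]
(i) Take $\ell=0$ and $b(r)=[r]^q$, and use Remark \ref{rmk:power}. For the second equation in \eqref{eq:models}, put $u=[U]^m$, $q=1/m$ and $p=2$. Then $U=[u]^{1/m}$ is a locally H\"older continuous function of $u$.

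(ii) Take $n=0$, $b(r)=r$ and $\alpha=1/2$. A stationary solution solves \eqref{eq:main} with $u_0=u$ for every $T$. If $\Omega=\R^d$ and $f=0$, we may let $F_0\downarrow0$, taking $\bar t$ and $T$ correspondingly large. Then $R\to\infty$ in \eqref{eq:osc}, so $u$ is constant.
\end{proof}

\section{Proof of Proposition \ref{prop:reg}}\label{sec:reg}

Let $\eta_r$ be the density at time $r$ of the $\alpha$-stable subordinator, so that
$$
\int_0^\infty e^{-\varsigma s}\eta_r(s)\dd s=e^{-r\varsigma^\alpha},\qquad\eta_r(s)=r^{-1/\alpha}\eta_1(sr^{-1/\alpha}).
$$
The function $g(s):=s^{1+\alpha}\eta_1(s)$ is bounded and tends to $\alpha/\Gamma(1-\alpha)$ as $s\to\infty$ \cite[Section 14]{Sato}. We stop the subordinator at an independent exponential time and define
$$
h_\lambda(s):=\lambda\int_0^\infty e^{-\lambda r}\eta_r(s)\dd r,\qquad\kappa^\lambda:=\lambda h_\lambda.
$$
Then $h_\lambda(s)=\lambda^{1/\alpha}h_1(\lambda^{1/\alpha}s)$ is a probability density on $(0,\infty)$, and
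$$
\kappa^\lambda(s)=s^{-1-\alpha}\int_0^\infty re^{-r}g\left(s(\lambda/r)^{1/\alpha}\right)\dd r.
$$
Dominated convergence gives \eqref{eq:kappa}.

The Laplace transform of $h_\lambda$ is $\lambda/(\lambda+\varsigma^\alpha)$. Comparing Laplace transforms, we find
$$
h_\lambda*\frac{t^{-\alpha}}{\Gamma(1-\alpha)}=\lambda\Big(1-\int_0^th_\lambda(s)\dd s\Big),
$$
where $*$ is convolution on $(0,\infty)$. Put $V:=b(u)-b(u_0)$, which vanishes for $t\le0$. It follows that
$$
\partial_t\left(h_\lambda*I_t^{1-\alpha}V\right)=\lambda(V-h_\lambda*V)=\int_{-\infty}^t\left(b(u(z))-b(u(s,X))\right)\kappa^\lambda(t-s)\dd s=:\mathcal D_\lambda(z).
$$
The function $\mathcal D_\lambda$ is bounded.

For a function $\psi$, put $\psi_\lambda(t,X):=\int_0^\infty h_\lambda(s)\psi(t+s,X)\dd s$. If $\psi\in C_c^\infty((0,T)\times O)$, then the restriction of $\psi_\lambda$ to $t\ge0$ is admissible in Definition \ref{def:sol}~(ii). Fubini's theorem gives
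\begin{equation}\label{eq:yosida}
\int\psi\,\mathcal D_\lambda\dd z+\cE(u,\psi_\lambda)=\int_{\{t>0\}}f\psi_\lambda\dd z.
\end{equation}

Fix $T'<T$ and a compact set $O'\subset O$. For $\varphi\in\cX$ supported in $(-\infty,T']\times O'$, we have
$$
|\cE(u,\varphi)|\le C(u,T',O,O')\|\varphi\|_{\cX}.
$$
For the local term, and for pairs of points that both lie over $O$, this follows from H\"older's inequality and Definition \ref{def:sol}~(i). The remaining pairs that contribute are at distance at least $\operatorname{dist}(O',\partial O)$, and for them we use that $u$ is bounded.

Translations act isometrically and continuously on $\cX$. Hence mollifications converge in $\cX$, the map $\psi\mapsto\psi_\lambda$ is a contraction on $\cX$, and $\psi_\lambda\to\psi$ in $\cX$ as $\lambda\to\infty$. The first two facts extend \eqref{eq:yosida} to every $\psi\in\cX$ with compact support in $(0,T)\times O$. Letting $\lambda\to\infty$ in \eqref{eq:yosida} gives \eqref{eq:reg}. \qed

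\end{document}
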